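\documentclass{article}
\usepackage[a4paper,hmargin=1.1in,vmargin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\mK}{\mathcal{K}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\mT}{\mathcal{T}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\ev}{ev}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

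\title{Ihara's Constant and the Limits of Arithmetic Secret Sharing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Function fields with many rational places yield arithmetic secret sharing schemes with arbitrarily many players over a fixed field $\Fq$. Since Chen and Cramer found this construction, it has been asked whether such function fields are needed. We prove that they are, as soon as the thresholds are close to optimal: from any such scheme we construct a function field of small genus with a rational place for nearly every player.
As a consequence, the asymptotic corruption tolerance $\widehat{\tau}(q)$ is governed by Ihara's constant $A(q)$. There is an absolute constant $c$ such that, for every $q$,
\[\frac{1}{A(q)+c}\le 1-\widehat{\tau}(q)\le\frac{4}{A(q)}.\]
The upper bound is that of Chen and Cramer, while the earlier lower bounds had order $1/q$. We also show that, over large fields, algebraic geometric codes have the best possible trade-off between the rate of a code and the minimum distance of its $d$-th power, up to a factor $1-1/d+o(1)$ in the gap to the product Singleton bound.
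\end{abstract}

\section{Introduction}

Function fields with many rational places entered coding theory with the work of Goppa~\cite{G81}, and they have since become a standard tool in cryptography and in complexity theory. In asymptotic applications their quality is measured by Ihara's constant
\[A(q)=\limsup_{g\to\infty}\frac{N_q(g)}{g},\]
where $N_q(g)$ is the largest number of rational places that a function field of genus $g$ over $\Fq$ can have. One has $A(q)\le\sqrt q-1$~\cite{VD83}, with equality for square $q$~\cite{Ihara}, and $A(q)$ is at least a positive constant times $\log q$ for all $q$~\cite{Serre}. For prime $q$ even its order of magnitude is unknown.

One of the principal applications is to arithmetic secret sharing, a basic primitive of secure computation~\cite{CDM00}. In its simplest form, an element of $\Fq$ is shared linearly among $n$ players, each of whom receives one element of $\Fq$. Any $t$ players learn nothing, while the product of two secrets is determined by the products of the shares of any $n-t$ players. This forces $3t\le n-1$. The \emph{asymptotic corruption tolerance} $\widehat\tau(q)$, introduced in~\cite{CCCX09}, is the largest limit of $3t/(n-1)$ that can be reached when $q$ is fixed and $n$ grows. Chen and Cramer~\cite{CC06} proved that $\widehat\tau(q)\ge1-4/A(q)$. Cascudo, Cramer and Xing~\cite{CCX14} improved this for small fields by means of torsion limits and Riemann-Roch systems.

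Much less is known in the other direction. The bounds on the threshold gap in~\cite{CCX13} show that $1-\widehat\tau(q)$ is at least of order $1/q$. This leaves a gap between $1/q$ and $1/\sqrt q$ for square $q$, and between $1/q$ and $1/\log q$ for prime $q$. Behind it lies the question, discussed for instance in~\cite{CCMZ15,CXY20}, of whether function fields with many rational places can be avoided in this subject.

We show that near the optimal thresholds they cannot be avoided, because the scheme itself gives rise to such a function field. There are two applications.

First, we prove a converse to the theorem of Chen and Cramer. Consider a scheme with $k$ secrets and $t$-privacy, in which $d$-fold products are determined by any $r$ shares, and put $\gamma=r-1-d(t+k-1)$. Their construction achieves $\gamma=2dg$ from a function field of genus $g$ with $n+k$ rational places. We prove that \emph{every} scheme for which $\gamma+1$ is a small enough fraction of $t+k$ and of $n-r$ yields a function field of genus at most $\gamma/(d-1)$ with $n-O(d(\gamma+1))$ rational places. All but $O(d(\gamma+1))$ of the shares are values of functions at these places. It follows that
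\begin{equation}\label{eq:intro}
\frac{1}{A(q)+c}\le 1-\widehat{\tau}(q)\le\frac{4}{A(q)}
\end{equation}
for all $q$, with $c$ an absolute constant. So $1-\widehat\tau(q)$ has order exactly $1/\sqrt q$ for square $q$. Over prime fields, improving the order of magnitude of the known schemes is equivalent to improving that of Serre's bound on $A(q)$.

Second, we consider linear codes of rate $R$ whose $d$-th power has relative distance $\delta$. Randriambololona~\cite{Ran13} proved the product Singleton bound $dR+\delta\le1$, while algebraic geometric codes reach $dR+\delta=1-d/A(q)$. For fixed $d$ and $\delta$ and large $q$, we prove that $dR+\delta\le1-(d-1-o(1))/A(q)$.

Both applications rest on an inverse theorem for codes whose square has about twice their dimension. The problem of describing such codes is discussed in~\cite{Cou21}. For MDS codes $C$, Mirandola and Z\'emor~\cite{MZ15} treated the case $\dim C^2=2\dim C-1$. Recently Couvreur, Tanisali and Z\'emor~\cite{CTZ26} treated the case $\dim C^2=2\dim C$ with $C^2$ also MDS. These cases correspond to genus at most one, whereas asymptotic questions require an excess that is proportional to the length. Couvreur and Z\'emor~\cite{CZ24} handle a proportional excess for subspaces of a field. For codes, the main difficulty is to construct that field. In geometric language, the problem is a relative of the conjectures of Eisenbud and Harris~\cite{EH82} on points that impose few conditions on quadrics.

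Our results have three limitations. They do not close the factor $4$ in~\eqref{eq:intro}. The constant $c$ is large, so the numerical bounds for small fields are not improved. Finally, they do not exclude constructions without function fields whose thresholds are far from optimal.

The main results are Theorems~\ref{thm:sss} and~\ref{thm:tau} (arithmetic secret sharing) and Theorem~\ref{thm:rate} (powers of codes). Section~\ref{sec:squares} contains the preliminaries and the inverse theorem for squares. In Section~\ref{sec:powers} we extend it to higher powers and remove its hypothesis on the minimum distance. The applications are given in Sections~\ref{sec:sss} and~\ref{sec:rate}.

\section{Codes with Small Squares}\label{sec:squares}

\subsection{Preliminaries}

A \emph{code} is a subspace of $\Fq^\Omega$, where $\Omega$ is a finite set of coordinates. Words are multiplied coordinatewise, and $1$ denotes the all-one word. Unless stated otherwise, a function field $F/\Fq$ has full constant field $\Fq$; see~\cite{St09} for the basic theory. We use the following notation.
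\begin{itemize}
\item $NN'$--the span of the products of elements of the spaces $N$ and $N'$;
\item $N^d$--the product of $d$ copies of $N$;
\item $N|_W$--the restriction of a code $N$ to a set $W$ of coordinates;
\item $\rk_N(W)$--the dimension of $N|_W$;
\item $N(-W)$--the subcode of words of $N$ that vanish on $W$;
\item $\supp N$--the set of coordinates at which some word of $N$ is nonzero;
\item $\mL(G)$ and $\ell(G)$--the Riemann-Roch space of a divisor $G$ and its dimension.
\end{itemize}

\begin{lemma}\label{lem:elem}
Let $N,N'$ be codes.
\begin{enumerate}
\item[{\rm (i)}] $\dim NN'\ge\rk_N(\supp N')$.
\item[{\rm (ii)}] If the nonzero words of $N$ have at most $s$ zeros and $\rk_N(W)<\dim N$, then $|W|\le\rk_N(W)+s+1-\dim N$.
\item[{\rm (iii)}] Some word of $N$ has weight at least $(1-1/q)|\supp N|$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), extend scalars to an infinite field and multiply $N$ by a word whose support is $\supp N'$. For (ii), add coordinates to $W$ until its rank is $\dim N-1$; some nonzero word vanishes on the resulting set. For (iii), take the average weight.
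\end{proof}

We need two linear versions of Kneser's theorem. For a subspace $T$ of an algebra, let $\St(T)=\{x:xT\subset T\}$.

\begin{theorem}[\cite{HLX02,BSZ18,MZ15}]\label{thm:kneser}
Let $S,T$ be nonzero finite-dimensional $K$-subspaces of a field extension of $K$, or of the algebra $K^\Omega$. Then $\dim ST\ge\dim S+\dim T-\dim\St(ST)$.
\end{theorem}

Every code $T$ is a direct sum of indecomposable codes with disjoint supports, which we call its \emph{components}. Their number $m(T)$ is the dimension of $\St(T)$, computed in $\Fq^{\supp T}$; see~\cite{MZ15}. Note that $\St(T)\subset\St(TT')$.

The next lemma follows the method of Lev and Smeliansky~\cite{LS95}, which was carried over to function fields in~\cite{CZ24}.

\begin{lemma}\label{lem:degree}
Let $V,S$ be finite-dimensional subspaces of a function field $F/\Fq$, with $1\in V$, $F=\Fq(V)$ and $\dim S\ge2$. Let $G$ be the least divisor with $S\subset\mL(G)$. Then
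\[\dim VS\ge\dim V+\min\{\deg G,\ \dim S-1+v/2\},\]
where we may take
\begin{enumerate}
\item[{\rm (i)}] $v=\dim V$, if $V\subset\mL(H)$ for a divisor $H$ with $\deg H<\deg G$;
\item[{\rm (ii)}] $v=\dim S-1$, if $1\in S\subset V$.
\end{enumerate}
\end{lemma}
\begin{proof}
After dividing $S$ by one of its elements if necessary, choose a basis $1,s_2,\dots,s_m$ of $S$. Take indeterminates $t_2,\dots,t_m$ and put
\[L=F(t_2,\dots,t_m),\qquad\tau=\sum_it_is_i,\qquad L_0=\Fq(t_2,\dots,t_m,\tau).\]
In the constant field extension $L/\Fq(t_2,\dots,t_m)$ of $F/\Fq$, the pole divisor of $\tau$ is $G$. Hence $[L:L_0]=\deg G$.

The multiplication map $\pi:L_0\otimes_{\Fq}F\to L$ is surjective. Its source is a Dedekind domain, whose fraction field is the constant field extension of $F$ by $L_0$. So $\ker\pi$ defines a place $Q$ of degree $\deg G$ of that extension. For a subspace $N\subset F$, write $\overline N=\pi(L_0\otimes N)$. Since $\ell(G-Q)\le1$, we have $\dim_{L_0}\overline S\ge m-1$. In case (i) we also have $\ell(H-Q)=0$. Thus $\dim_{L_0}\overline V\ge v$ in both cases.

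The nonzero element $\tau\otimes1-\sum t_i\otimes s_i$ of $L_0\otimes S$ lies in $\ker\pi$. Multiplying it by $L_0\otimes V$ shows that
\[\dim VS\ge\dim V+\dim_{L_0}\overline V\,\overline S.\]
Let $L_1$ be the field $\St(\overline V\,\overline S)$. If $\overline V\subset L_1$, then $L_1=L$, and $\overline V\,\overline S=L$ has dimension $\deg G$. Otherwise $\dim\overline VL_1\ge2\dim L_1$. Then Theorem~\ref{thm:kneser}, applied to $\overline VL_1$ and $\overline S$, gives $\dim\overline V\,\overline S\ge\dim\overline S+\frac12\dim\overline V$.
\end{proof}

\subsection{The Inverse Theorem}

\begin{definition}
A code $C\subset\Fq^n$ is \emph{represented} on a function field $F/\Fq$, \emph{with degree at most $a$ and at most $b$ exceptions}, if there are a set $I$ of at least $n-b$ coordinates, distinct rational places $P_i$ $(i\in I)$ of $F$, and a divisor $G$ of degree at most $a$ whose support avoids these places, such that
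\[C|_I\subset\{(f(P_i))_{i\in I}:f\in\mL(G)\}.\]
\end{definition}

In particular, $F$ then has at least $n-b$ rational places. The main result of this section is the following.

\begin{theorem}\label{thm:inverse}
There is an absolute constant $c_0$ with the following property. Let $C\subset\Fq^n$ be a code of dimension $\kappa$ and let $h\ge1$ be an integer. Suppose that every nonzero word of $C$ has fewer than $\kappa+h$ zeros, and that
\[\dim C^2\le2\kappa+h,\qquad\kappa\ge c_0h,\qquad n-2\kappa\ge c_0h.\]
Then $C$ is represented on a function field $F/\Fq$, with degree at most $\kappa+c_0h$ and at most $c_0h$ exceptions. Moreover, for every $d\ge2$ with $d(\kappa+c_0h)<n-c_0h$, the genus $g$ of $F$ satisfies
\begin{equation}\label{eq:genus}
\dim C^d\ge d(\kappa-1)+1+(d-1)g.
\end{equation}
\end{theorem}

The proof imitates the action of functions of small degree on a Riemann-Roch space. We first find a small code $\mA$ such that multiplication by $\mA$ nearly preserves $C$. Next we select coordinates that will play the role of poles, and we modify the spaces until the order of a pole behaves exactly as it does on a curve. The multipliers then become commuting endomorphisms of a module over $\Fq[T]$, and $F$ is obtained from the algebra that they generate.

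\subsection{Proof of Theorem~\ref{thm:inverse}}

Put $u=\Lambda h$, where $\Lambda$ is a large integer. All constants implied by $O(\cdot)$ are absolute and do not depend on $\Lambda$. We choose $\Lambda$ large with respect to these constants, and then $c_0$ large with respect to $\Lambda$. Thus every term $O(h)$ below is as small a fraction of $u$ as we need, and every term $O(u)$ is as small a fraction of $\kappa$ and of $n-2\kappa$ as we need.

By Lemma~\ref{lem:elem}, every set $W$ of coordinates satisfies
\begin{equation}\label{eq:rank}
\rk_{C^2}(W)\ge\rk_C(W)\ge\min\{\kappa,|W|-h\}.
\end{equation}
We also have
\begin{equation}\label{eq:plotkin}
n/q\le6h.
\end{equation}
Indeed, take a two-dimensional subcode that vanishes on $\kappa-2$ coordinates. Every other coordinate is a zero of one of its $q+1$ lines, and each line has at most $h+1$ such zeros. Hence $n/2\le n-\kappa+2\le(q+1)(h+1)\le3qh$.

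\subsubsection*{Multipliers}

Part (iii) of the next lemma is Petridis's argument~\cite{Pet12}; see~\cite{Lec14} for its linear form. The dual of the square, which we use to find $\mA$, is also the source of the auxiliary codes in~\cite{CTZ26}.

\begin{lemma}\label{lem:mult}
There are a set $\Omega$ of $n-O(u)$ coordinates and codes $\mA,\mB\subset\Fq^\Omega$, with $1\in\mA$ and $\mB\subset C|_\Omega$, such that the following hold.
\begin{enumerate}
\item[{\rm (i)}] $\dim\mA=u+O(h)$, $\dim\mB\ge\kappa-O(u)$ and $\dim\mA\mB\le\dim\mB+u+O(h)$.
\item[{\rm (ii)}] Every nonzero word of $\mA$ has at most $u+O(h)$ zeros.
\item[{\rm (iii)}] For every code $V$, every subcode $N\subset V\mB$ and every $j\ge0$,
\[\dim\mA^jV\mB-\dim\mA^jN\le2^j(\dim V\mB-\dim N).\]
\end{enumerate}
\end{lemma}
\begin{proof}
The words of $C$ that vanish on $u$ given coordinates have at most $u+h$ common zeros, by~\eqref{eq:rank}. By Lemma~\ref{lem:elem}(iii) and~\eqref{eq:plotkin}, one of them, say $w$, has a zero set $Z$ with $u\le|Z|\le u+7h$. Let $\Omega$ be the complement of $Z$.

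Let $W\subset\Omega$ consist of an information set of $C^2|_\Omega$ and $h+1$ further coordinates. The dual of $C^2|_W$ has dimension $h+1$, so by~\eqref{eq:rank} its support has more than $\kappa$ elements. It therefore contains a word $\psi$ of weight at least $\kappa-6h$. Define a bilinear form on $C\times C^2(-Z)$ by
\[\beta(a,y)=\sum_{i\in W}\psi_ia_iy_i/w_i.\]
Let $A_0$ and $Y_0$ be its left and right kernels. Then
\begin{equation}\label{eq:kernels}
\dim Y_0-\dim A_0=\dim C^2(-Z)-\kappa\le\kappa-u+2h.
\end{equation}
As $\psi$ is orthogonal to $C^2|_W$, we have $w\in A_0$ and $wC\subset Y_0$. Since $\dim wC=\kappa$, this gives $\dim A_0\ge u-2h$.

On the other hand, the map $a\mapsto\psi a/w$ sends $A_0$ into the dual of $C^2(-Z)|_W$. This dual has dimension $|W|-\dim C^2(-Z)\le|Z|+h+1$. The kernel of the map has dimension at most $7h$, by~\eqref{eq:rank}. So $\dim A_0=u+O(h)$.

If $a\in A_0$, $b\in C(-Z)$ and $a'\in C$, then $\beta(a',ab)=\beta(a,a'b)=0$. Hence $A_0\,C(-Z)\subset Y_0$. Put $\mA=w^{-1}A_0|_\Omega$ and $B_0=C(-Z)|_\Omega$. From~\eqref{eq:kernels} and $\dim B_0\ge\kappa-|Z|$ we obtain
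\[\partial:=\dim\mA B_0-\dim B_0\le u+O(h).\]

Let $a\in\mA$ be nonzero, with zero set $X$. Both $a$ and every nonzero word of $B_0$ have fewer than $\kappa+h$ zeros, so multiplication by $a$ is injective on $B_0$. Its image lies in $(\mA B_0)(-X)$, whence $\rk_{B_0}(X)\le\rk_{\mA B_0}(X)\le\partial$. Therefore $\rk_C(Z\cup X)\le|Z|+\partial<\kappa$, and~\eqref{eq:rank} gives $|X|\le\partial+h$. This proves (ii).

Choose a subspace $\mB\subset B_0$ that minimizes $\dim\mA\mB-2\dim\mB$. Comparing it with $B_0$, we find
\[(\dim\mA\mB-\dim\mB)+(\dim B_0-\dim\mB)\le\partial,\]
which completes (i).

For a code $N$ and a word $v$, let $B'=\{b\in\mB:vb\in N\}$. Then $(N+v\mB)/N\cong\mB/B'$, and $\mA(N+v\mB)/\mA N$ is a quotient of $\mA\mB/\mA B'$. By minimality, the latter has dimension at most $2\dim(\mB/B')$. Adding the spaces $v\mB$ one at a time, for $v$ in a basis of $V$, proves (iii) for $j=1$. The general case follows by induction, replacing $V$ and $N$ by $\mA V$ and $\mA N$.
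\end{proof}

From now on we write $Y=\mA\mB$.

\begin{lemma}\label{lem:growth}
\begin{enumerate}
\item[{\rm (i)}] If $X\subset\Omega$ and $|X|\le\kappa/2$, then the words of $Y$ supported in $X$ form a space of dimension $O(h)$.
\item[{\rm (ii)}] Let $\Omega'\subset\Omega$ with $|\Omega\setminus\Omega'|\le\kappa/4$, and let $x\in\Fq^{\Omega'}$ have no zeros. Let $0\ne V\subset x^{-1}\mA|_{\Omega'}$ and $N\subset Y|_{\Omega'}$ be subspaces with $\dim N\ge2u$. Then some $z\in V$ satisfies
\[\dim(N+zN)\ge\dim N+\dim V-O(h).\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $V,N$ be any codes with $1\le\dim V\le\dim N$. Choose $\dim V-1$ coordinates in an information set of $N$, and a nonzero $z\in V$ that vanishes on them. Then
\begin{equation}\label{eq:growth}
\dim(N+zN)\ge\dim zN+\dim V-1.
\end{equation}
For (i), apply this to the restrictions of $\mA$ and $\mB$ to $\Omega\setminus X$. The nonzero words of $C$ have weight greater than $n-\kappa-h>\kappa$, and those of $\mA$ have at most $2u$ zeros. So neither the restriction nor the multiplication by $z$ lowers a dimension. Hence $\rk_Y(\Omega\setminus X)\ge\dim\mB+\dim\mA-1\ge\dim Y-O(h)$.

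In (ii), the kernel of multiplication by $z$ on $N$ has dimension $O(h)$ by (i), and we conclude by~\eqref{eq:growth}.
\end{proof}

\subsubsection*{The choice of poles}

\begin{lemma}\label{lem:poles}
There are $x\in\mA$ and disjoint sets $J,\Omega'\subset\Omega$, with $0.98u\le|J|\le2u$ and $|\Omega'|\ge n-O(u)$, such that
\begin{enumerate}
\item[{\rm (i)}] $x$ vanishes on $J$ and has no zero in $\Omega'$;
\item[{\rm (ii)}] $\mB|_J=\Fq^J$;
\item[{\rm (iii)}] every word of $Y^2$ that vanishes on $\Omega'$ also vanishes on $J$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first show that there is an absolute integer $b_0\ge1$ such that
\begin{equation}\label{eq:crude}
\dim\mA^3\mB^2-\rk_{\mA^3\mB^2}(\Omega\setminus X)\le b_0u\qquad\text{whenever }|X|\le(n-2\kappa)/2.
\end{equation}
The set $\Omega\setminus X$ has more than $2\kappa+2h$ elements. Take a nonzero $b\in\mB$. Its support in $\Omega\setminus X$ contains an information set of $\mB$. Take a nonzero $b'\in\mB$ that vanishes on all but one element of this information set, and put $N=b\mB+b'\mB$. Multiplication by $b'$ is injective on $\mB|_{\Omega\setminus X}$, so
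\[\rk_N(\Omega\setminus X)\ge2\dim\mB-1.\]
Since $\dim\mB^2\le2\kappa+h$, the codimension of $N$ in $\mB^2$ is $O(u)$. Apply Lemma~\ref{lem:mult}(iii), first to $N\subset\mB^2$ and then to $\mB\subset\mA\mB$. This gives
\[\dim\mA^3\mB^2\le\dim\mA^3N+O(u)\le2\dim\mA^3\mB+O(u)\le2\dim\mB+O(u).\]
As $N\subset\mA^3\mB^2$, we obtain~\eqref{eq:crude}.

Now choose $100b_0$ disjoint sets $D_j$, each of size $\dim\mA-1$, inside an information set of $\mB$. For each $j$ choose a nonzero $x_j\in\mA$ that vanishes on $D_j$. Delete from $\Omega$, for every $j$, the zeros of $x_j$ outside $D_j$, and call the remaining set $\Omega_*$. By Lemma~\ref{lem:mult}(ii), only $O(h)$ coordinates are deleted.

Let $\mK_j$ be the space of words of $(\mA^3\mB^2)|_{\Omega_*}$ that are supported in $D_j$. The sum of these spaces is direct. By~\eqref{eq:crude}, some $j$ therefore has $\dim\mK_j\le u/100$. For this $j$, let $\mK$ be the space of words of $Y^2|_{\Omega_*}$ that are supported in $D_j$. Then $\mA\mK\subset\mK_j$. By Lemma~\ref{lem:elem}(i) and (ii), we get $|\supp\mK|\le u/100+O(h)$. We may thus take
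\[x=x_j,\qquad\Omega'=\Omega_*\setminus D_j,\qquad J=(D_j\cap\Omega_*)\setminus\supp\mK.\qedhere\]
\end{proof}

We now work in the algebra $\Fq^{\Omega'}$, in which $x$ is invertible. Put $Y'=Y|_{\Omega'}$. If $y\in Y$ vanishes on $\Omega'$, then so does $y^2$, and hence $y$ vanishes on $J$. So each $i\in J$ defines a linear form $y\mapsto y(i)$ on $Y'$. These forms are independent, by Lemma~\ref{lem:poles}(ii). By Lemma~\ref{lem:poles}(iii), for $y_1,\dots,y_4\in Y'$ and $i\in J$,
\begin{equation}\label{eq:minor}
y_1y_2=y_3y_4\quad\Longrightarrow\quad y_1(i)y_2(i)=y_3(i)y_4(i).
\end{equation}

\subsubsection*{An exact filtration}

In the next lemma, one may think of $\rho_i(z)$ as the residue of $z$ at a simple pole, and of the $\lambda_{i,j}$ as Laurent coefficients.

\begin{lemma}\label{lem:filtration}
Let $U,M_{-1},M_0$ be codes. For $i$ in a finite set, let $\rho_i\ne0$, $\lambda_{i,-1}$ and $\lambda_{i,0}$ be linear forms on $U$, $M_{-1}$ and $M_0$ respectively. Suppose that
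\begin{equation}\label{eq:filtration}
UM_j\subset M_{j-1},\qquad\lambda_{i,j-1}(zm)=\rho_i(z)\lambda_{i,j}(m)\ \ (z\in U,\ m\in M_j),\qquad M_{j+1}=\bigcap_i\ker\lambda_{i,j}
\end{equation}
holds for $j=0$, where the last equation defines $M_1$. Suppose also that $UM_1\subset M_0$. Then there are unique spaces $M_j$ and forms $\lambda_{i,j}$ on $M_j$ such that~\eqref{eq:filtration} holds for all $j\ge0$.
\end{lemma}
\begin{proof}
Assume that~\eqref{eq:filtration} holds for $j$ and that $UM_{j+1}\subset M_j$. Choose $z_i\in U$ with $\rho_i(z_i)=1$. For $m\in M_{j+1}$ we are forced to define $\lambda_{i,j+1}(m)=\lambda_{i,j}(z_im)$. Then, for $z\in U$,
\[\lambda_{i,j}(zm)=\lambda_{i,j-1}(z_izm)=\rho_i(z)\lambda_{i,j}(z_im)=\rho_i(z)\lambda_{i,j+1}(m).\]
This identity also gives $UM_{j+2}\subset M_{j+1}$.
\end{proof}

The following proposition replaces our approximate relations by exact ones. Its proof uses the linear form of Dyson's $e$-transform, as in~\cite{HLX02}.

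\begin{proposition}\label{prop:exact}
There are subspaces $V\subset x^{-1}\mA|_{\Omega'}$ and $N_2\subset N_1\subset N_0\subset Y'$, a word $z_0\in V$ and an integer $e$, with $0.97u\le e\le2u$, such that
\begin{enumerate}
\item[{\rm (i)}] $1\in V$ and $\dim V\ge\max\{0.97u,\ e-O(h)\}$, and $N_1$ has codimension $O(u)$ in $Y'$;
\item[{\rm (ii)}] $VN_1\subset N_0$ and $VN_2\subset N_1$;
\item[{\rm (iii)}] $N_1=N_2+z_0N_2$, and multiplication by $z_0$ induces a bijection $N_1/N_2\to N_0/N_1$ between spaces of dimension $e$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $Y_*=\{y\in Y':y(i)=0\text{ for all }i\in J\}$. Consider the pairs $(U,M)$ of subspaces such that
\[1\in U\subset x^{-1}\mA|_{\Omega'},\qquad x\mB|_{\Omega'}\subset M\subset Y_*,\qquad UM\subset Y',\qquad\dim U+\dim M\ge\dim\mA+\dim\mB.\]
One such pair is $(x^{-1}\mA|_{\Omega'},x\mB|_{\Omega'})$. Choose one with $\dim M$ maximal. Since $\dim M\le\dim Y-|J|$, we have
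\[\dim U\ge|J|-O(h).\]
We claim that
\begin{equation}\label{eq:closed}
m\in M\ \text{ and }\ Um\subset Y_*\quad\Longrightarrow\quad Um\subset M.
\end{equation}
Indeed, put $U'=\{z\in U:zm\in M\}$ and $M'=M+Um$. Then $U'M'\subset UM$, and the sum of the dimensions is unchanged. So $(U',M')$ is again such a pair, and maximality gives $M'=M$.

By~\eqref{eq:minor}, the bilinear form $(z,m)\mapsto(zm)(i)$ on $U\times M$ has rank at most one, for every $i\in J$. Let $J_0$ be the set of $i$ for which it is nonzero. For these $i$, write
\[(zm)(i)=\rho_i(z)\lambda_{i,0}(m).\]
Since $M\subset Y_*$, we have $\rho_i(1)=0$. Put $M_{-1}=Y'$, $M_0=M$ and $\lambda_{i,-1}(y)=y(i)$. By~\eqref{eq:closed}, Lemma~\ref{lem:filtration} applies. We obtain spaces $M_0\supset M_1\supset\cdots$, each of codimension at most $|J|$ in the preceding one.

Lemma~\ref{lem:growth}(ii), applied to $U$ and $M_4$, shows that $\dim M_3/M_4\ge|J|-O(h)$. So there is a set $J_1\subset J_0$ of size $|J|-O(h)$ for which the forms $\lambda_{i,3}$ $(i\in J_1)$ are independent.

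Apply the same lemma to $M_1$ and to the common kernel in $U$ of the $\rho_i$ with $i\in J_0\setminus J_1$. It gives a word $z_0$ in this kernel such that the image of $z_0M_1$ in $M_0/M_1$ has dimension at least $|J|-O(h)$. Hence the set
\[J_2=\{i\in J_0:\rho_i(z_0)\ne0\}\subset J_1\]
has size $e\ge|J|-O(h)$. Let $V$ be the common kernel in $U$ of the $\rho_i$ with $i\in J_0\setminus J_2$. Then $1,z_0\in V$ and $\dim V\ge|J|-O(h)$.

We use Lemma~\ref{lem:filtration} a second time, now for $V$ and the index set $J_2$. We start from $N_{-1}=M_0$ and $N_0=M_1$, with the forms $\mu_{i,-1}=\lambda_{i,0}$ and $\mu_{i,0}=\lambda_{i,1}$. The hypothesis $VN_1\subset N_0$ holds: for $z\in V$, $m\in N_1$ and any $i\in J_0$, one of the two factors in $\lambda_{i,0}(zm)=\rho_i(z)\lambda_{i,1}(m)$ is zero. We obtain spaces $N_j$ and forms $\mu_{i,j}$, and (i) and (ii) hold.

By induction, $N_j$ contains $M_{j+1}$, and $\mu_{i,j}$ restricts to $\lambda_{i,j+1}$ on it. So $(\mu_{i,2})_{i\in J_2}$ maps $N_2$ onto $\Fq^{J_2}$. In the coordinates $\mu_{i,j}$, multiplication by $z_0$ acts as the invertible diagonal matrix with entries $\rho_i(z_0)$. It therefore induces bijections $N_2/N_3\to N_1/N_2\to N_0/N_1$ between spaces of dimension $e$. This proves (iii).
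\end{proof}

\subsubsection*{Construction of the function field}

The passage from Proposition~\ref{prop:exact} to commuting operators is analogous to the flat extension theorems for moment matrices~\cite{LM09}, with $\Fq[T]$ in place of the ground field.

\begin{proposition}\label{prop:curve}
There are a function field $F/\Fq$ of genus $O(h)$, a set $\Omega_1\subset\Omega'$ of $n-O(u)$ coordinates, distinct rational places $P_i$ $(i\in\Omega_1)$, and a divisor $G_0$ whose support avoids them, such that
\[\deg G_0\le\kappa+O(u)\qquad\text{and}\qquad N_1|_{\Omega_1}\subset\ev\mL(G_0),\]
where $\ev f=(f(P_i))_{i\in\Omega_1}$.
\end{proposition}
\begin{proof}
We shall use repeatedly that a set $W\subset\Omega'$ with $\rk_V(W)<\dim V$ has at most $2u$ elements. This follows from Lemma~\ref{lem:mult}(ii).

\medskip\noindent\emph{Step 1: a module and its endomorphisms.}
Define the $\Fq[T]$-module
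\[\mM=(\Fq[T]\otimes N_1)\big/\langle T\otimes m-1\otimes z_0m:\ m\in N_2\rangle.\]
The relations form a free module of rank $\dim N_2$, and every nonzero relation has its leading coefficient in $N_2$. So $\mM$ has rank $e$. Define
\[\varepsilon:\mM\to\Fq^{\Omega'},\quad f\otimes m\mapsto f(z_0)m,\qquad\qquad\iota:N_0\to\mM,\quad m+z_0m'\mapsto1\otimes m+T\otimes m',\]
where $m,m'\in N_1$. The map $\iota$ is well defined by Proposition~\ref{prop:exact}(iii): we have $N_0=N_1+z_0N_1$, and $m+z_0m'=0$ implies $m'\in N_2$. Clearly $\varepsilon\iota$ is the identity.

The torsion submodule $\mT$ of $\mM$ is contained in $\iota(N_1)$. Indeed, represent an element outside $\iota(N_1)$ by a polynomial of least degree. Its leading coefficient is not in $N_2$, so no nonzero multiple of it is a relation.

For $z\in V$, define an $\Fq[T]$-linear endomorphism $\theta_z$ of $\mM$ by
\[\theta_z(1\otimes m)=\iota(zm)\qquad(m\in N_1).\]
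It respects the relations, since $m\in N_2$ gives $zm\in N_1$ and hence $T\iota(zm)=\iota(z_0zm)$. For $m\in N_2$ we have $\theta_z\theta_{z'}\iota(m)=\iota(zz'm)$. Moreover, $\iota(N_2)$ generates $\mM$, because $N_1=N_2+z_0N_2$. So the $\theta_z$ commute. We also have $\theta_1=1$, $\theta_{z_0}=T$ and $\varepsilon\theta_z=z\varepsilon$.

Let $R$ be the $\Fq$-algebra generated by the $\theta_z$. It is commutative and finite over $\Fq[T]$. If the $i$-th coordinate $\varepsilon_i$ of $\varepsilon$ is nonzero, there is a homomorphism $\chi_i:R\to\Fq$ such that
\[\varepsilon_i\theta=\chi_i(\theta)\varepsilon_i\quad(\theta\in R).\]
For $z\in V$, the value $\chi_i(\theta_z)$ is the $i$-th coordinate of $z$. Thus $\rk_V(W)$ is at most the number of distinct $\chi_i$ with $i\in W$.

\medskip\noindent\emph{Step 2: degenerate coordinates.}
The code $N_1\cap\mB|_{\Omega'}$ has codimension $O(u)$ in $C|_{\Omega'}$. By~\eqref{eq:rank}, only $O(u)$ coordinates have $\varepsilon_i=0$. We discard them.

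Suppose that $\varepsilon_i(\mT)\ne0$. Then $\varepsilon_i$ is nonzero on the primary component of the $R$-module $\mT$ at $\ker\chi_i$. The image of this component under $\varepsilon$ is a nonzero subcode of $N_1$, supported on $\{i':\chi_{i'}=\chi_i\}$. Any $j<\dim V$ distinct characters of this kind thus give $j$ independent words of $Y'$, supported together on at most $2u$ coordinates. By Lemma~\ref{lem:growth}(i), $j=O(h)$. So there are only $O(h)$ such characters, and they account for at most $2u$ coordinates. We discard these as well.

\medskip\noindent\emph{Step 3: the main component.}
The Artinian algebra $R\otimes_{\Fq[T]}\Fq(T)$ acts faithfully on $\mM\otimes_{\Fq[T]}\Fq(T)$. Write it as a product of local rings with residue fields $F_a$, and let $\bigoplus_a\mM_a$ be the corresponding decomposition of the module. If $d_a=[F_a:\Fq(T)]$ and $l_a\ge1$ is the length of $\mM_a$, then
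\[\sum_al_ad_a=e.\]
Let $\fp_a$ be the kernel of $R\to F_a$, and let $W_a$ be the set of remaining coordinates with $\chi_i(\fp_a)=0$. A power of $\prod_a\fp_a$ annihilates $\mM/\mT$, so the sets $W_a$ cover all remaining coordinates.

For $z\in V$, the operator $\theta_z$ is integral over $\Fq[T]$. Since $\iota(N_0)=\iota(N_1)+T\iota(N_1)$, the operator $\theta_z/T$ preserves the $\Fq[1/T]$-span of the image of $\iota(N_1)$ in $\bigoplus_a\mM_a$. It is therefore integral over $\Fq[1/T]$. Consequently the image of $\theta_z$ in $F_a$ lies in $\mL(H_a)$, where $H_a$ is the pole divisor of $T$.

Let $K_a$ be the full constant field of $F_a$, and let $f_a=[K_a:\Fq]$. For $i\in W_a$, extend $\chi_i$ to a homomorphism from the integral closure of $\Fq[T]$ in $F_a$ to $\overline{\mathbb F}_q$. After composing with automorphisms of $\overline{\mathbb F}_q/\Fq$, we may assume that these extensions agree on $K_a$. Together they define a $K_a$-linear map on $\mL(H_a)$ whose image contains $V|_{W_a}$. Hence
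\[\rk_V(W_a)\le\dim_{K_a}\mL(H_a)\le d_a/f_a+1.\]

Call $a$ \emph{small} if $d_a/f_a\le0.9e$. The ranks $\rk_V(W_a)$ of the small indices are less than $\dim V$, and their sum is at most $2e<3\dim V$. Merge these indices into groups for as long as the sum of the ranks in each group stays below $\dim V$. At most five groups remain, so the small indices account for at most $10u$ coordinates. We discard them.

Since $n-O(u)$ coordinates are left, some index $a$ is not small. It is unique, and $f_a=l_a=1$. Put $F=F_a$, $H=H_a$ and $\mO=R/\fp_a\subset F$. Then $F$ has full constant field $\Fq$, and $\deg H\le e$. The map $V\to\mL(H)$ is injective, because $|W_a|>2u$. We identify $V$ with its image, so that $F=\Fq(V)$. As $\ell(H)\ge e-O(h)>1+\frac12\deg H$, Clifford's theorem shows that $H$ is non-special. So the genus of $F$ is $\deg H+1-\ell(H)=O(h)$.

Let $\phi:\mM\to\mM_a\cong F$ be the projection. For a remaining coordinate $i$, choose $\theta\in\prod_{b\ne a}\fp_b$ with $\chi_i(\theta)\ne0$. A power of $\theta$ maps $\ker\phi$ into $\mT$. Hence $\varepsilon_i$ factors through the fractional $\mO$-ideal $\phi(\mM)$.

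\medskip\noindent\emph{Step 4: rational places.}
Let $\widetilde\mO$ be the integral closure of $\mO$ in $F$. A character $\chi:\mO\to\Fq$, with kernel $\fm$, determines the effective divisor $Q_\chi$ of the ideal $\fm\widetilde\mO$. These divisors are nonzero, pairwise disjoint, and disjoint from $H$. If $\deg Q_\chi=1$, then $\widetilde\mO=\mO+\fm\widetilde\mO$. By Nakayama's lemma, $\mO_\fm$ is then the valuation ring of the rational place $Q_\chi$.

Take $j<\dim V$ distinct characters with $\deg Q_\chi\ge2$. The subspace of $V$ that they annihilate lies in $\mL(H-\sum Q_\chi)$. Hence $\dim V-j\le e-2j+1$, that is, $j=O(h)$. So there are only $O(h)$ such characters, and we discard the at most $2u$ coordinates that belong to them.

Next we keep only one coordinate for each character. By Lemma~\ref{lem:elem}(ii), every $W$ with $\rk_V(W)<\dim V$ satisfies $|W|-\rk_V(W)\le0.04u$. So at most $0.04u$ coordinates are lost. Otherwise we could take for $W$ a set of $\lfloor0.04u\rfloor+1$ lost coordinates, together with the kept coordinates that have the same characters.

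Let $\Omega_1$ be the set that remains, and put $P_i=Q_{\chi_i}$. The ideal $\phi(\mM)$ is free of rank one locally at $P_i$. Hence there is $w_i\in F^*$ such that $\varepsilon_i(m)=(w_i\phi(m))(P_i)$ for all $m\in\mM$. By weak approximation, choose $w\in F^*$ with $(w/w_i)(P_i)=1$ for all $i$, and replace $\phi$ by $w\phi$. Then the space $S_0=\phi\iota(N_1)$ satisfies $\ev S_0=N_1|_{\Omega_1}$.

\medskip\noindent\emph{Step 5: the degree.}
Let $G_0$ be the least divisor with $S_0\subset\mL(G_0)$. Its support avoids the $P_i$, because the functions in $S_0$ are regular at $P_i$ and do not all vanish there. We have $\dim S_0=\kappa+O(u)$, so $\deg G_0>\deg H$. Also $VS_0\subset\phi\iota(N_0)$, so $\dim VS_0\le\dim S_0+e$. Since $\frac32\dim V-1>e$, Lemma~\ref{lem:degree}(i) forces
\[\deg G_0\le\dim S_0+e-\dim V\le\kappa+O(u).\qedhere\]
\end{proof}

It remains to pass from a subcode to the whole of $C$, and to sharpen the bound on the genus.

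\begin{proof}[End of the proof of Theorem~\ref{thm:inverse}]
The map $\ev$ is injective on $\mL(2G_0)$, since $2\deg G_0<|\Omega_1|$. Let $S_1=\{s\in\mL(G_0):\ev s\in C|_{\Omega_1}\}$. By Proposition~\ref{prop:curve}, $\dim S_1\ge\kappa-O(u)$. Comparing valuations at a rational place gives $\dim S_1^2\ge2\dim S_1-1$. Hence $\ev S_1^2$ has codimension $O(u)$ in $C^2|_{\Omega_1}$.

Fix $y\in C$. By what precedes, the space
\[S_y=\{s\in S_1:\ y\cdot\ev s\in\ev\mL(2G_0)\}\]
has dimension $m$ with $\kappa-O(u)\le m\le\kappa$. For nonzero $s\in S_y$, write $y\cdot\ev s=\ev w_s$ with $w_s\in\mL(2G_0)$.

Let $X\subset\Omega_1$ have $m-2$ elements, and let $s\in S_y$ be nonzero and vanish at the $P_i$ with $i\in X$. Then
\[{\rm div}(s)+G_0=\sum_{i\in X}P_i+E_s,\qquad E_s\ge0,\quad\deg E_s=O(u).\]
The function $w_s$ vanishes at the same $P_i$. So $w_s/s$ lies in $\mL(G_0+E_s)$, and it takes the value $y_i$ at every $P_i$ with $i\notin X$ and $P_i\notin\supp E_s$.

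This quotient does not depend on $s$ when $X$ is fixed. Indeed, the difference of two such quotients has a pole divisor of degree at most $\deg G_0+O(u)$ relative to $G_0$; more precisely, it lies in $\mL(G_0+E_s+E_{s'})$, a space of degree $\kappa+O(u)$. It vanishes at $n-\kappa-O(u)$ places outside the support of this divisor, and so it is zero. The quotient does not depend on $X$ either, since two sets that differ in one element admit a common $s$. We denote it by $f_y$.

Using two disjoint sets $X$, we find an effective divisor $E_y$ such that $f_y\in\mL(G_0+E_y)$ and $f_y(P_i)=y_i$ whenever $P_i\notin\supp E_y$. Its degree is at most a bound $\Delta=O(u)$ that does not depend on $y$. Counting zeros once more shows that $y\mapsto f_y$ is linear. It is injective, because the nonzero words of $C$ have weight greater than $\kappa$.

Call a pair $(Q,j)$, with $Q$ a place and $j\ge1$, a \emph{fault} of $y$ if $\nu_Q(f_y)+\nu_Q(G_0)\le-j$. Call a coordinate $i\in\Omega_1$ a fault of $y$ unless $f_y$ is regular at $P_i$ with value $y_i$. Each word has at most $2\Delta$ faults. The words without a given fault form a subspace, so any fault that occurs is shared by at least half of the words. Hence at most $4\Delta$ faults occur in all.

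Let $S=\{f_y:y\in C\}$, and let $G$ be the least divisor with $S\subset\mL(G)$. Then $\deg G\le\kappa+O(u)$. Let $I$ be obtained from $\Omega_1$ by deleting the faults and the at most $h$ coordinates outside $\supp C$. Then $I$ and $G$ give the required representation of $C$.

Finally, suppose that $d(\kappa+c_0h)<n-c_0h$. Then evaluation on $I$ is injective on $\mL(dG)$, so $\dim C^d\ge\dim S^d$. We have $\deg G\ge\kappa-1>2g-2$, and so the Riemann-Roch theorem gives $\deg G\ge\kappa-1+g$.

To estimate $\dim S^d$ we may assume that $1\in S$. Then $F=\Fq(S)$. Otherwise $G$ would be the conorm of a divisor of degree at most $\frac12\deg G$ in $\Fq(S)$, and this would give $\kappa\le1+\frac12\deg G$. As $\deg G\le\frac32(\kappa-1)$, Lemma~\ref{lem:degree}(ii) with $V=S^j$ yields
\[\dim S^{j+1}\ge\dim S^j+\deg G\ge\dim S^j+\kappa-1+g\qquad(j\ge1).\]
Summing over $j<d$ gives~\eqref{eq:genus}.
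\end{proof}

\section{Codes with Small Powers}\label{sec:powers}

The axioms of secret sharing only constrain words whose secret is nonzero, so they give no lower bound on a minimum distance. We therefore need a version of Theorem~\ref{thm:inverse} whose hypotheses concern only ranks on large sets of coordinates.

\begin{theorem}\label{thm:powers}
There is an absolute constant $c_1\ge1$ with the following property. Let $d\ge2$, $\kappa_0\ge1$ and $\gamma\ge0$ be integers, and put $r=d(\kappa_0-1)+1+\gamma$ and $h=\gamma+1$. Suppose that
\[\kappa_0\ge c_1dh\qquad\text{and}\qquad n-r\ge c_1d^2h.\]
Let $C\subset\Fq^n$ be a code with $\dim C^d\le r$, such that
\[\rk_C(X)\ge\kappa_0\quad\text{and}\quad\rk_{C^d}(X)\ge r-\gamma\qquad\text{whenever }|X|=r.\]
Then $C$ is represented on a function field of genus at most $\gamma/(d-1)$, with degree at most $\kappa_0+c_1dh$ and at most $c_1dh$ exceptions.
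\end{theorem}
\begin{proof}
Put $\omega=n-r$ and $\kappa=\dim C$. Then $d\kappa\ge d\kappa_0\ge r-h$. By the hypotheses, a subcode $T\subset C^d$ with $|\supp T|=w$ has dimension at most $\max\{w-\omega,0\}+\gamma$. We claim that moreover
\begin{equation}\label{eq:components}
\dim T+(d-1)m(T)\le\max\{w-\omega,0\}+2dh.
\end{equation}
If $w\le\omega$, then $m(T)\le\dim T\le\gamma$, and the left side is at most $d\gamma$. Otherwise, take a minimal sum of components whose support has size $w_1>\omega$. It has at most $\gamma+1$ components, and so it contributes at most $w_1-\omega+dh$. By induction on $w$, and since $\omega\ge2dh$, the other components contribute at most $w-w_1+dh$. This proves~\eqref{eq:components}.

Let $N\subset C$ be a nonzero subcode with support $W$. Theorem~\ref{thm:kneser}, applied in $\Fq^W$, gives
\begin{equation}\label{eq:steps}
\dim NC^j\ge\dim NC^{j-1}+\rk_C(W)-m(NC^{d-1})\qquad(1\le j<d).
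\end{equation}
Together with~\eqref{eq:components}, this yields
\begin{equation}\label{eq:star}
\dim N+(d-1)\rk_C(W)\le\max\{|W|-\omega,0\}+2dh,
\end{equation}
which also holds for $N=0$.

Take $N=C$. Then~\eqref{eq:star} gives $d\kappa\le r+2dh$, so $\kappa\le\kappa_0+O(h)$. Since $\dim C^d\ge r-\gamma$, inequality~\eqref{eq:components} gives $(d-1)m(C^d)\le3dh$. By~\eqref{eq:steps},
\begin{equation}\label{eq:square}
\dim C^2\le r-(d-2)\kappa+3dh\le2\kappa+4dh.
\end{equation}

We next show that every word of $C$ has weight at most $7dh$ or at least $n-\kappa-5dh$. Let $W$ be the support of a nonzero word. Let $N$ be the subcode of $C$ supported in $W$, let $N'=C(-W)$, and put $W'=\supp N'$. Then
\[\dim N\ge\kappa-\rk_C(W')-(n-|W|-|W'|),\qquad\rk_C(W')\ge\dim N'=\kappa-\rk_C(W).\]
There are three cases.
\begin{itemize}
\item Suppose that $|W|>\omega$ and $|W'|>\omega$. Adding~\eqref{eq:star} for $N$ and $N'$ gives $d\kappa-n\le4dh-2\omega$. Hence $\omega\le5dh$, which is impossible.
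\item Suppose that $|W'|\le\omega$. Then~\eqref{eq:star} for $N'$ gives $\dim N'\le2h$, so $\rk_C(W)\ge\kappa-2h$. Now~\eqref{eq:star} for $N$ gives $|W|\ge n-\kappa-5dh$.
\item Suppose that $|W|\le\omega$. Then~\eqref{eq:star} for $N$ gives $\rk_C(W)\le4h$, so $\dim N'\ge\kappa-4h$. Now~\eqref{eq:star} for $N'$ gives $|W'|\ge n-7dh$, so $|W|\le7dh$.
\end{itemize}

It follows that the words of weight at most $7dh$ form a subspace. By Lemma~\ref{lem:elem}(iii), its support has at most $14dh$ elements. Deleting these coordinates leaves a code $C'$ of dimension $\kappa'$ with $\kappa_0\le\kappa'\le\kappa$. The nonzero words of $C'$ have at most $\kappa'+O(dh)$ zeros, and $\dim C'^2\le2\kappa'+O(dh)$ by~\eqref{eq:square}.

If $c_1$ is large enough, Theorem~\ref{thm:inverse} applies to $C'$ with a parameter $O(dh)$ in place of $h$. This gives the representation. Since $d\kappa'\le r+2dh$ and $n-r\ge c_1d^2h$, inequality~\eqref{eq:genus} applies too. It gives $r\ge d(\kappa_0-1)+1+(d-1)g$, that is, $(d-1)g\le\gamma$.
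\end{proof}

\section{Application 1: Arithmetic Secret Sharing}\label{sec:sss}

We use the definition of~\cite{CCX14}, in an equivalent form. The first $k$ coordinates of a vector in $\Fq^k\times\Fq^n$ form its \emph{secret}, and the other $n$ coordinates are its \emph{shares}.

\begin{definition}
Let $k,t\ge1$, $d\ge2$ and $t<r\le n$. An \emph{$(n,t,d,r)$-arithmetic secret sharing scheme for $\Fq^k$ over $\Fq$} is a subspace $\mS\subset\Fq^k\times\Fq^n$ such that
\begin{enumerate}
\item[{\rm (i)}] for any $t$ shares and any $s\in\Fq^k$, some word of $\mS$ has secret $s$ and vanishes on these shares;
\item[{\rm (ii)}] every word of $\mS^d$ that vanishes on $r$ shares has secret zero.
\end{enumerate}
Its \emph{share code} is the projection $C\subset\Fq^n$ of $\mS$, and its \emph{deficiency} is $\gamma=r-1-d(t+k-1)$.
\end{definition}

No uniformity of the shares is assumed. The theorem of Chen and Cramer~\cite{CC06}, in the form given in~\cite[Section~4]{CCX14}, says the following. If a function field of genus $g$ has at least $n+k$ rational places and $n>2dg+(d+1)t+dk-d$, then there is an $(n,t,d,n-t)$-scheme for $\Fq^k$. Thus deficiency $2dg$ can be achieved. Our converse reads as follows.

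\begin{theorem}\label{thm:sss}
Let $\mS$ be an $(n,t,d,r)$-arithmetic secret sharing scheme for $\Fq^k$ over $\Fq$, with deficiency $\gamma$. Then $\gamma\ge0$. Suppose that
\[t+k\ge c_1d(\gamma+1)\qquad\text{and}\qquad n-r\ge c_1d^2(\gamma+1).\]
Then there is a function field $F/\Fq$ of genus at most $\gamma/(d-1)$ with at least $n-c_1d(\gamma+1)$ rational places. The share code of $\mS$ is represented on $F$, with degree at most $t+k+c_1d(\gamma+1)$ and at most $c_1d(\gamma+1)$ exceptions.
\end{theorem}
\begin{proof}
We check the hypotheses of Theorem~\ref{thm:powers} for the share code $C$, with $\kappa_0=t+k$.

By (ii), the secret is a nonzero linear function on $C^d$. So some row of a systematic generator matrix of $C^d$ has a nonzero secret. This row vanishes on at least $\dim C^d-1$ shares, whence $\dim C^d\le r$.

Next, let $\beta$ be a set consisting of $k_\beta\ge1$ secret coordinates and some shares. Suppose that in $\mS|_\beta$ the shares determine the secret coordinates. We claim that
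\begin{equation}\label{eq:privacy}
\dim\mS|_\beta\ge k_\beta+t.
\end{equation}
Let $j=\dim\mS|_\beta-k_\beta$. The shares in $\beta$ have rank $k_\beta+j$, so we can choose $j+1$ independent ones. The words of $\mS|_\beta$ that vanish on them form a space of dimension $k_\beta-1$. If $j<t$, then by (i) this space projects onto $\Fq^{k_\beta}$, which is absurd. This proves~\eqref{eq:privacy}.

Let $X$ be a set of $r$ shares, and let $X^+$ be its union with the secret coordinates. If $y\in\mS$ vanishes on $X$, then $y^d$ has secret zero, and hence so does $y$. Thus~\eqref{eq:privacy} with $\beta=X^+$ gives $\rk_C(X)\ge t+k$.

Now let $\beta$ be the support of a component of $\mS^d|_{X^+}$, and suppose that it contains $k_\beta\ge1$ secret coordinates. This component is $(\mS|_\beta)^d$. As it is a direct summand, its shares determine its secret coordinates. Taking $d$-th powers of words, we see that the same is true in $\mS|_\beta$. The component is indecomposable, so Theorem~\ref{thm:kneser} and~\eqref{eq:privacy} give
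\[\dim(\mS|_\beta)^d\ge d(k_\beta+t-1)+1.\]
The numbers $k_\beta$ add up to $k$, and $t\ge1$. Summing over these components, we obtain
\[\rk_{C^d}(X)=\dim\mS^d|_{X^+}\ge d(k+t-1)+1=r-\gamma.\]
In particular $\gamma\ge0$, and Theorem~\ref{thm:powers} applies.
\end{proof}

\begin{corollary}\label{cor:asymptotic}
Fix $q$ and $d\ge2$. Consider a family of $(n,t,d,r)$-arithmetic secret sharing schemes for $\Fq^k$ over $\Fq$, with $n\to\infty$, $(t+k)/n\to\alpha$ and $r/n\to\rho$. Then
\[\rho-d\alpha\ge\min\left\{\frac{\alpha}{c_1d},\ \frac{1-\rho}{c_1d^2},\ \frac{d-1}{A(q)+c_1d^2}\right\}.\]
\end{corollary}
\begin{proof}
Put $\epsilon=\rho-d\alpha=\lim\gamma/n$, and suppose that $\epsilon$ is smaller than the first two terms. Then Theorem~\ref{thm:sss} applies for large $n$. It gives function fields of genus at most $(\epsilon+o(1))n/(d-1)$ with at least $(1-c_1d\epsilon-o(1))n$ rational places. As $c_1d\epsilon<\alpha<1$, the number of places tends to infinity. By the Hasse-Weil bound, so does the genus. The definition of $A(q)$ now gives
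\[1-c_1d\epsilon\le\frac{A(q)\,\epsilon}{d-1},\]
and so $\epsilon$ is at least the third term.
\end{proof}

Recall that $\widehat\tau(q)$ is the upper limit, as $n\to\infty$, of the largest value of $3t/(n-1)$ for which an $(n,t,2,n-t)$-arithmetic secret sharing scheme for $\Fq$ over $\Fq$ exists.

\begin{theorem}\label{thm:tau}
There is an absolute constant $c$ such that, for every prime power $q$,
\[\frac1{A(q)+c}\le1-\widehat\tau(q)\le\frac4{A(q)}.\]
In particular, if $q$ is a square, then
\[1-\frac4{\sqrt q-1}\le\widehat\tau(q)\le1-\frac1{\sqrt q+c}.\]
\end{theorem}
\begin{proof}
The inequality $1-\widehat\tau(q)\le4/A(q)$ is the result of~\cite{CC06} if $A(q)>4$, and it is trivial otherwise. For the other inequality we may assume that $\widehat\tau(q)\ge\frac12$, provided that $c\ge2$. Apply Corollary~\ref{cor:asymptotic} to a family that attains $\widehat\tau(q)$. Here $d=2$, $\alpha=1-\rho=\widehat\tau(q)/3\ge\frac16$ and $\rho-2\alpha=1-\widehat\tau(q)$. Hence
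\[1-\widehat\tau(q)\ge\min\left\{\frac1{24c_1},\ \frac1{A(q)+4c_1}\right\},\]
and we may take $c=24c_1$. For square $q$, use $A(q)=\sqrt q-1$.
\end{proof}

\begin{remark}
By Serre's bound, $A(q)$ is bounded away from zero and tends to infinity with $q$. So $(1-\widehat\tau(q))A(q)$ lies between two positive absolute constants for all $q$, and between $1-o(1)$ and $4$ as $q\to\infty$. The theorem can also be read as a lower bound on Ihara's constant:
\[A(q)\ge\frac1{1-\widehat\tau(q)}-c.\]
For example, any construction that achieves $1-\widehat\tau(p)=o(1/\log p)$ for primes $p$ would prove that $A(p)/\log p\to\infty$.
\end{remark}

\section{Application 2: Asymptotic Bounds for Powers of Codes}\label{sec:rate}

Following~\cite{Ran13}, let $\alpha_q^{\langle d\rangle}(\delta)$ be the upper limit, as $n\to\infty$, of the largest rate of a code $C\subset\Fq^n$ such that $C^d$ has minimum distance at least $\lfloor\delta n\rfloor$. For $0<\delta<1$, algebraic geometric codes and the product Singleton bound give~\cite{Ran13}
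\begin{equation}\label{eq:known}
\frac{1-\delta}d-\frac1{A(q)}\le\alpha_q^{\langle d\rangle}(\delta)\le\frac{1-\delta}d.
\end{equation}
Over large fields, most of the term $1/A(q)$ turns out to be unavoidable.

\begin{theorem}\label{thm:rate}
Let $d\ge2$ and $0<\delta<1$. For all but finitely many prime powers $q$,
\[\frac{1-\delta}d-\frac1{A(q)}\le\alpha_q^{\langle d\rangle}(\delta)\le\frac{1-\delta}d-\frac{1-1/d}{A(q)+c_1d^2}.\]
\end{theorem}
\begin{proof}
Take a family of codes $C$, of length $n\to\infty$ and dimension $\kappa$, that attains $R=\alpha_q^{\langle d\rangle}(\delta)$. Put
\[\omega=\lfloor\delta n\rfloor-1,\qquad r=n-\omega,\qquad\gamma=r-1-d(\kappa-1).\]
Then $\gamma/n$ tends to $\epsilon=1-\delta-dR$, and $0\le\epsilon\le d/A(q)$ by~\eqref{eq:known}. Since $A(q)\to\infty$, all but finitely many $q$ satisfy $R>c_1d\epsilon$ and $\delta>c_1d^2\epsilon$. Fix such a $q$, and let $n$ be large.

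No nonzero word of $C^d$ vanishes on $r$ coordinates, and hence no nonzero word of $C$ does. So $\dim C^d\le r$, and both codes keep their dimensions on every set of $r$ coordinates.

Let $m=m(C^d)$. The Singleton bound for the components gives $m\omega\le n-\dim C^d$. Theorem~\ref{thm:kneser} gives $\dim C^d\ge d\kappa-(d-1)m$. Together they yield
\[(m-1)(\omega-d+1)\le\gamma.\]
Thus $\gamma\ge0$. Since $\delta>\epsilon$, we also get $m=1$, and hence $\dim C^d\ge r-\gamma$.

Theorem~\ref{thm:powers} therefore applies with $\kappa_0=\kappa$. As in the proof of Corollary~\ref{cor:asymptotic}, we conclude that $\epsilon\ge(d-1)/(A(q)+c_1d^2)$. This is the asserted upper bound.
\end{proof}

\end{document}
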